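# Strict slowdown of gluon saturation in the JIMWLK equation at finite $N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The JIMWLK equation is a stochastic evolution for an $SU(N)$-valued field on the plane which describes QCD at high energy. Its saturation scale is usually predicted to grow with the same exponent $\lambda_*\approx4.88$ as in its mean field approximation, the Balitsky–Kovchegov equation. We construct the JIMWLK dynamic without cutoffs and prove that this prediction fails for every $N\ge2$: for homogeneous initial data, the exponent is strictly smaller than $\lambda_*$. The proof combines fractional moments, as used for directed polymers, with a second-order short-time expansion in the noise.

**Contents.** 1 Introduction. 2 Construction of the dynamic. 3 The adjoint dipole. 4 Fractional moments of homogeneous fields. 5 Short-time estimates. 6 Finishing the proof. 7 Symbolic index.

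## 1 Introduction

The subject of this article is the leading order, fixed coupling JIMWLK equation [JKLW97, ILM01, Wei02]. In Langevin form [BIW03, LM13] it is the Itô equation

$$
dV_x=\sum_a\int\mathcal K(x,z)\cdot\big(V_xT_a-V_zT_aV_z^*V_x\big)\,\xi^a(dz,dt)+\frac1{2\pi}\int|\mathcal K(x,z)|^2\big(V_z\operatorname{tr}(V_z^*V_x)-V_x\big)\,dz\,dt \tag{1.1}
$$

for a field of Wilson lines $V(t)\colon\mathbb R^2\to SU(N)$. Here $\xi$ is a white noise, $\operatorname{tr}$ is the normalised trace, and $\mathcal K(x,z)$ is essentially $(x-z)/|x-z|^2$. The time $t$ is the rapidity multiplied by $\alpha_sN/\pi$. Definitions are given in Section 1.1.

The basic observable is the dipole $S_{xy}=\operatorname{tr}(V_x^*V_y)$. It satisfies

$$
\partial_t\mathbb ES_{xy}=\frac1{2\pi}\int M_{xyz}\,\mathbb E\big(S_{xz}S_{zy}-S_{xy}\big)\,dz,\qquad M_{xyz}=\frac{|x-y|^2}{|x-z|^2|y-z|^2}. \tag{1.2}
$$

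Factorising the expectation, as is appropriate for $N=\infty$, gives the Balitsky–Kovchegov (BK) equation [Bal96, Kov99]. The *saturation scale* $Q_s(t)$ is the inverse of the distance at which $\mathbb ES_{xy}(t)$ departs from $1$. For the BK equation, the travelling wave analysis of [IIM02, MT02, MP03] gives

$$
\lim_{t\to\infty}\frac{\log Q_s(t)^2}{t}=\lambda_*:=\min_{0<\gamma<1}\frac{\chi(\gamma)}\gamma\approx4.883,\qquad\chi(\gamma)=2\psi(1)-\psi(\gamma)-\psi(1-\gamma), \tag{1.3}
$$

where $\psi$ is the digamma function. The minimum is attained at $\gamma_c\approx0.6275$.

That analysis uses only the linearisation of (1.2) at $S=1$, the BFKL equation, which does not depend on $N$. For this reason (1.3) is commonly stated for the JIMWLK equation as well, see for instance [Beu10, Sec. II]. We show that it is false there. For every finite $N\ge2$,

$$
\limsup_{t\to\infty}\frac{\log Q_s(t)^2}{t}<\lambda_* .
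$$

**Motivation and related results.** Whether the JIMWLK and BK equations describe the same physics is recorded as an open question in [Mun14]. The simulations of [RW04] found close agreement between them. The larger simulations of [KKRW09] found the JIMWLK evolution with $N=3$ to be 3–5% slower. They concern finite lattices and finite times, and leave open whether a gap persists as $t\to\infty$. The usual finite $N$ closure, the Gaussian truncation, cannot detect a gap, since it is dynamically equivalent to the BK equation [KKRW09]. It was observed recently in [LT26] that this closure fails for four-gluon correlators even where scattering is weak, which is consistent with the mechanism found here.

A reduction of the exponent is known to arise when the equation is changed by adding pomeron loops [IT05]. We add nothing to the equation. The slowdown is caused by the colour fluctuations already present in (1.1), which act as a multiplicative noise ahead of the front. In this respect it resembles the slowdown of KPP fronts by multiplicative noise [EZG94], and the gap between quenched and annealed free energies of directed polymers in dimension $1+1$ [CV06, Lac10].

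We take from the polymer and pinning literature the combination of fractional moments with a change of measure [DGLT09, Lac10], and the use of a tilt which is quadratic in the noise [GLT10, Lac10]. Equation (1.1) is nonlinear and matrix valued, so it has neither a positive path expansion nor a comparison principle. Most of our work goes into replacing these. We are not aware of an earlier mathematical construction of (1.1), so we also give one.

### 1.1 Background and setup

Fix $N\ge2$ and let $G=SU(N)$. For $N\times N$ matrices put $\operatorname{tr}=N^{-1}\operatorname{Tr}$ and $|A|^2=\operatorname{tr}A^*A$. Let $(T_a)$ be a basis of $\mathfrak{su}(N)$ with $\operatorname{Tr}T_a^*T_b=\delta_{ab}/(2\pi N)$, so that

$$
\sum_aT_aAT_a=-\frac1{2\pi}\big(\operatorname{tr}A-N^{-2}A\big).
$$

The coefficients of (1.1) are $X_a(V_z,V_x)$ and $B(V_z,V_x)$, where

$$
X_a(g,v)=vT_a-gT_ag^*v,\qquad B(g,v)=\frac12\sum_aX_a\big(g,X_a(g,v)\big)=\frac1{2\pi}\big(g\operatorname{tr}(g^*v)-v\big).
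$$

The $\xi^a$ are independent $\mathbb R^2$-valued white noises on $\mathbb R^2\times\mathbb R_+$. With $\langle z\rangle=(1+|z|^2)^{1/2}$, we set

$$
K(x)=\frac x{|x|^2},\qquad k(z)=\frac z{\langle z\rangle^2},\qquad\mathcal K(x,z)=K(x-z)+k(z).
$$

Without $k$, equation (1.1) is the Itô form of the update [LM13, Eq. (18)]. The term $k$ removes an infrared divergent global rotation $V\mapsto gVg'$. It has no effect on *invariant observables*, by which we mean functions of finitely many $V_x(t)$ that are unchanged by such rotations. The *cutoff equation* is (1.1) with the kernel

$$
\mathcal K_n(x,z)=\mathbf 1_{|z|\le n}\big(K_n(x-z)+k(z)\big),\qquad K_n(x)=\frac x{|x|^2+n^{-2}}.
$$

**Definition 1.1.** Let $\beta\in(0,1)$. A measurable random field $V\colon\mathbb R^2\to G$ is *$\beta$-regular* if $\mathbb E|V_x-V_y|^2\le C|x-y|^{2\beta}$ for all $x,y$. It is *homogeneous* if its law is translation invariant. A *solution* is a progressively measurable $G$-valued field, $\beta$-regular locally uniformly in $t$, such that (1.1) holds almost surely for each $x$.

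**Theorem 1.2.** *For every $\beta$-regular $V(0)$ independent of $\xi$, equation (1.1) has a unique global solution. For each $(x,t)$, $V_x(t)$ is the $L^2$ limit of the solutions of the cutoff equations. The laws of their invariant observables do not change if $k$ is omitted from $\mathcal K_n$.*

We use one known formula. The BFKL operator

$$
\mathcal Lf_{xy}=\frac1{2\pi}\int M_{xyz}\big(f_{xz}+f_{zy}-f_{xy}\big)\,dz
$$

satisfies $\mathcal L|x-y|^{2\gamma}=\chi(\gamma)|x-y|^{2\gamma}$ for $\gamma\in(0,1)$, see [Mue94]. The function $\chi$ is smooth on $(0,1)$ and $\chi\ge4\log2>1$.

### 1.2 Main result

Fix a threshold $c_0\in(0,1)$ and define

$$
Q_s(t)^{-1}=\inf\big\{|x-y|:\ \mathbb E\big(1-\operatorname{Re}S_{xy}(t)\big)\ge c_0\big\}.
$$

**Theorem 1.3.** *For every $N\ge2$ there exists $\kappa_N>0$ such that, for every $c_0\in(0,1)$ and every homogeneous $\beta$-regular initial condition with $\beta>\gamma_c$,*

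$$
\limsup_{t\to\infty}\frac{\log Q_s(t)^2}t\le\lambda_*-\kappa_N .
$$

**Remark 1.4.** The condition $\beta>\gamma_c$ is the steepness condition under which (1.3) is derived. The McLerran–Venugopalan initial condition [MV94] has $1-\mathbb ES_{xy}=O\big(|x-y|^2\log(1/|x-y|)\big)$ at short distances, so it is covered. The statement (1.3) about the BK equation plays no role in our proofs.

We deduce Theorem 1.3 from a bound on the adjoint dipole amplitude $U_{xy}=1-|S_{xy}|^2$.

**Proposition 1.5.** *Let $\gamma\in(\frac12,1)$. There exist $\kappa>0$ and $\theta\in(\frac1{2\gamma},1)$, depending only on $N$ and $\gamma$, with the following property. For every homogeneous $\beta$-regular initial condition with $\beta>\gamma$ there exists $C$ such that, for all $x,y,t$,*

$$
\mathbb E\,U_{xy}(t)^\theta\le C\big(|x-y|^{2\gamma}e^{(\chi(\gamma)-\kappa)t}\big)^\theta. \tag{1.4}
$$

*Proof of Theorem 1.3.* Apply Proposition 1.5 with $\gamma=\gamma_c$. Fix $x,y,t$ and let $\Pi=|x-y|^{2\gamma}e^{(\chi(\gamma)-\kappa)t}$. The only issue is that $U$ does not see the centre of $G$.

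There exists $\epsilon_N>0$ with the following property. If $U_{x'y'}\le\epsilon_N$, then $V_{x'}^*V_{y'}$ lies within $CU_{x'y'}^{1/2}$ of a unique nearest central element $c_{x'y'}$. Moreover $c_{x'y'}c_{y'z'}=c_{x'z'}$ whenever all three are defined.

Let $\Omega$ be the event that $U_{x'y'}\le\epsilon_N$ for every dyadic subsegment $[x',y']$ of $[x,y]$. Since $2\gamma\theta>1$,

$$
\mathbb P(\Omega^c)\lesssim\sum_{n\ge0}2^n\big(2^{-2\gamma n}\Pi\big)^\theta\lesssim\Pi^\theta .
$$

On $\Omega$, $c_{xy}$ is the product of the $c_{x'y'}$ over the subsegments of generation $n$. By $\beta$-regularity, the probability that $\Omega$ occurs and one of these factors differs from $1$ is at most $C_{t,x,y}2^{n-2\beta n}$, which tends to zero.

Thus $c_{xy}=1$ almost surely on $\Omega$, and there $1-\operatorname{Re}S_{xy}\lesssim U_{xy}\le U_{xy}^\theta$. It follows that $\mathbb E(1-\operatorname{Re}S_{xy})\lesssim\Pi^\theta$, which gives the theorem with $\kappa_N=\kappa/\gamma_c$. ∎

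Several questions remain open.

1. We prove no lower bound on $Q_s(t)$. We expect that $t^{-1}\log Q_s(t)^2$ has a positive limit $\lambda_N$ and that $\lambda_N\to\lambda_*$ as $N\to\infty$.
2. Our $\kappa_N$ is not explicit. The analogy with polymers suggests a gap of order $N^{-4}$, but this is only a heuristic.
3. The proof uses scale invariance, so it does not apply to running coupling.

### 1.3 Idea of proof

A first moment bound gives (1.4) with $\kappa=0$. The gain comes from the following steps.

1. In Section 3 we show that $U$ is a subsolution of the BFKL equation up to a martingale. Testing it against a weight spread over $1/\delta$ consecutive scales gives a supermartingale $Z$. The spreading costs $O(\delta^2)$ in the growth rate.

2. Since only $1/\delta$ scales contribute to $Z$, its logarithm should have a quadratic variation of order $\delta$ per unit time. This would lower the growth rate of $\mathbb EZ^\theta$ by about $(1-\theta)\delta$, which beats the cost.

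3. The difficulty is that the noise coefficient of $Z$ vanishes on commuting configurations. We therefore go to second order. The drift of $U$ is an Itô correction, so it is the trace of the second derivative of $U$ in the noise. In Section 5 we construct at each scale a bounded martingale whose covariance with $Z$ over a short time recovers this trace. Either the trace is comparable to $Z$, because $\chi>0$, or the drift already falls well short of the BFKL rate.

4. The errors in this expansion are bounded in Section 4 by homogeneity, which reduces them to deterministic power counting. In Section 6 we tilt the measure and choose $1-\theta=1/\log(1/\delta)$.

### 1.4 Notation

We write $\mathbb E_0$ for expectation given $V(0)$, and $K_{xz}=K(x-z)$. Note that $|K_{xz}-K_{yz}|^2=M_{xyz}$. For $x,y\in\mathbb R^2$ we put

$$
r=|x-y|,\qquad R_-=|x|\wedge|y|,\qquad R_+=|x|\vee|y|,\qquad\varrho=1+R_+ .
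$$

Given a third point $z$, we let $r_-\le r_+$ be its distances to $x$ and $y$. For a tuple $\mathbf x$ of distinct non-zero points, $\Theta(\mathbf x)$ is the maximum of $\rho$ and $1/\rho$, where $\rho$ ranges over the distances between points of $\mathbf x\cup\{0\}$.

Constants in $\lesssim$ may always depend on $N$. In Sections 4–6 they depend only on $N$, $\gamma$ and a small exponent $\epsilon$ which is fixed in terms of $\gamma$.

## 2 Construction of the dynamic

We first solve the cutoff equation. If $V_z$ in (1.1) is replaced by a given $G$-valued field $\tilde V_z$, we obtain the Itô form of the linear Stratonovich equation $dV_x=V_x\circ dR_x-\circ\,dL_x\,V_x$, where

$$
dR_x=\sum_a\int\mathcal K_n(x,z)\cdot T_a\,\xi^a(dz,dt),\qquad dL_x=\sum_a\int\mathcal K_n(x,z)\cdot\tilde V_zT_a\tilde V_z^*\,\xi^a(dz,dt).
$$

Its solution is $G$-valued. Since $\sup_x\|\mathcal K_n(x,\cdot)\|_{L^2}<\infty$, the Picard iteration $\tilde V\mapsto V$ converges in the norm $\sup_x(\mathbb E|V_x|^2)^{1/2}$ and gives a unique solution.

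Let $\Phi$ be smooth on $G^m$. Write $X_a^{(i)}$ for the vector field $X_a(g,\cdot)$ acting on the $i$-th variable, where $g$ is a parameter and is never differentiated. Given points $x_1,\dots,x_m$, put $\mathcal D_z^a=\sum_i\mathcal K(x_i,z)X_a^{(i)}$, evaluated at $g=V_z$. Itô's formula for $\Phi(V_{x_1},\dots,V_{x_m})$ reads

$$
d\Phi=\sum_a\int\mathcal D_z^a\Phi\cdot\xi^a(dz,dt)+\frac12\sum_a\int\mathcal D^a_z\cdot\mathcal D_z^a\Phi\,dz\,dt, \tag{2.1}
$$

and likewise with $\mathcal K_n$. The function $\operatorname{tr}(v_1^*v_2)$ is annihilated by $X_a^{(1)}+X_a^{(2)}$. So (2.1) gives (1.2), with $|\mathcal K_n(x,z)-\mathcal K_n(y,z)|^2$ in place of $M_{xyz}$ for the cutoff equation.

**Lemma 2.1.** *The solutions of the cutoff equations satisfy $\mathbb E|V_x(t)-V_y(t)|^2\le Ce^{Ct}|x-y|^{2\beta}$ uniformly in $n$.*

*Proof.* The vector $K_n(x)$ is the horizontal part of the inversion of $(x,1/n)\in\mathbb R^3$. Hence $|\mathcal K_n(x,z)-\mathcal K_n(y,z)|^2\le M_{xyz}$.

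Next, $S_{xy}-S_{xz}S_{zy}$ is the inner product of the components of $V_x$ and $V_y$ orthogonal to $V_z$. Its modulus is therefore at most $|V_x-V_z||V_y-V_z|$. By scaling,

$$
\int M_{xyz}|x-z|^\beta|y-z|^\beta\,dz=C_\beta|x-y|^{2\beta},\qquad0<\beta<1. \tag{2.2}
$$

Let $f(t)=\sup_{x\ne y}|x-y|^{-2\beta}\,\mathbb E|V_x-V_y|^2$. This is locally bounded, because $\mathcal K_n$ is Lipschitz in $x$ and compactly supported in $z$. Since $|V_x-V_y|^2=2(1-\operatorname{Re}S_{xy})$, we obtain $f(t)\le f(0)+C\int_0^tf$, and Grönwall's lemma applies. ∎

**Lemma 2.2.** *Let $V$ solve (1.1) with a kernel $\mathcal K'$ which differs from $\mathcal K$ or $\mathcal K_n$ by a square integrable function of $z$. Let $h\in L^2(\mathbb R^2,\mathbb R^2)$. There are adapted $G$-valued processes $g_L,g_R$, started at $1$, such that $g_LVg_R$ solves (1.1) with kernel $\mathcal K'(x,z)+h(z)$. The new white noise is given by $\sum_aT_a\xi'^a=g_R^*(\sum_aT_a\xi^a)g_R$.*

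*Proof.* Define $R$ and $L$ as above, with $h$ in place of $\mathcal K_n(x,\cdot)$ and with $\tilde V=V$. Solve $dg_R=\circ\,dR\,g_R$ and $dg_L=-g_L\circ dL$. By Itô's product rule, the martingale part of $g_LV_xg_R$ is

$$
g_L\Big(\sum_a\int(\mathcal K'+h)\cdot X_a(V_z,V_x)\,\xi^a\Big)g_R ,
$$

and its drift is $g_L\big(\int(|\mathcal K'|^2+2\mathcal K'\cdot h+|h|^2)B(V_z,V_x)\,dz\big)g_R$. Conjugating the $T_a$ by $g_R$ puts this in the form (1.1). ∎

*Proof of Theorem 1.2.* Let $\mathsf m(dx)=\langle x\rangle^{-4}dx$ and $\mathsf d(x,z)=|x-z|/(\langle x\rangle\langle z\rangle)$. Up to constants, these are the area measure and the chordal distance on the sphere. In complex notation $\mathcal K(x,z)=(1+\bar xz)/((\bar x-\bar z)\langle z\rangle^2)$, so

$$
|\mathcal K(x,z)|\le\frac{\langle x\rangle}{|x-z|\langle z\rangle},\qquad|\mathcal K(x,z)|^2dz\le\frac{\mathsf m(dz)}{\mathsf d(x,z)^2}. \tag{2.3}
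$$

The same bounds hold for $\mathcal K_n$ up to a constant, since $|K_n(x)-K(x)|\lesssim(|x|\langle x\rangle)^{-1}$.

Let $V',V''$ be solutions on $[0,T]$ with kernels $\mathcal K',\mathcal K''$, each equal to $\mathcal K$ or to some $\mathcal K_n$. Put $e(t)=\int\mathbb E|V'_x-V''_x|^2\,\mathsf m(dx)$ and fix $\rho\in(0,\frac12)$.

The maps $X_a$ and $B$ are Lipschitz on $G^2$ and vanish on the diagonal. In Itô's formula for $e$, we use the first property where $\mathsf d(x,z)>\rho$. Elsewhere we use the second, together with $\beta$-regularity and $|x-z|^\beta\le\mathsf d^\beta(\langle x\rangle^{2\beta}+\langle z\rangle^{2\beta})$. By (2.3) and the symmetry of $\mathsf d$,

$$
e'(t)\le C_1\log(1/\rho)\,e(t)+C_T(\rho^\beta+\mathsf e),
$$

where $C_1$ depends only on $N$ and

$$
\mathsf e=\iint|\mathcal K'-\mathcal K''|\,(|\mathcal K'|+|\mathcal K''|)\,(1\wedge|x-z|^\beta)\,dz\,\mathsf m(dx).
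$$

Hence $e(t+s)\le\rho^{-C_1s}\big(e(t)+C_Ts(\rho^\beta+\mathsf e)\big)$. By dominated convergence, $\mathsf e\to0$ as the cutoffs are removed. Letting $\rho\to0$ afterwards shows that $e\to0$ on an interval of length $\beta/(2C_1)$, and by iteration on $[0,T]$.

This proves uniqueness, and that the cutoff solutions are Cauchy in $L^2(\mathbb P\otimes\mathsf m)$. Lemma 2.1 upgrades both statements to every $x$. It also allows us to pass to the limit in (1.1) by dominated convergence. The last assertion of the theorem is Lemma 2.2 with $h=-k\mathbf 1_{|z|\le n}$. ∎

**Corollary 2.3.** *Let $V$ be a solution.*

*(a) For $x_0\in\mathbb R^2$ and $\lambda>0$, the field $x\mapsto V_{x_0+\lambda x}$ becomes a solution after global rotations as in Lemma 2.2. Its noise on a set $A$ is a predictable rotation of the rescaled noise $\xi$ on $x_0+\lambda A$.*

*(b) If $V(0)$ is homogeneous, then the law of $(V(0),U)$ is translation invariant. If $g,g'$ are independent and Haar distributed, then $gV(t)g'$ is homogeneous.*

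*Proof.* The transformed field solves (1.1) with $k(z)$ replaced by $\lambda k(x_0+\lambda z)$, and the difference of these functions is in $L^2$. This gives (a). By construction the solution is a measurable function of its initial condition and noise, so (b) follows from (a). ∎

## 3 The adjoint dipole

Let $U(v_1,v_2)=1-|\operatorname{tr}v_1^*v_2|^2$ and $d=\sqrt U$. Then $\sqrt2\,d(v_1,v_2)$ is the Hilbert–Schmidt distance between the projections onto $\mathbb Cv_1$ and $\mathbb Cv_2$. So $d$ is a metric on the quotient $\bar G$ of $G$ by its centre, equivalent to the Riemannian one. The fields $X_a(g,\cdot)$ descend to $\bar G$ and vanish at $g$. We write $d_{il}=d(v_i,v_l)$ and $d_{xy}=d(V_x,V_y)$.

Using $v_3$ as the parameter $g$, define

$$
F_a(v_1,v_2,v_3)=X_a^{(1)}U=-X_a^{(2)}U,\qquad\Delta(v_1,v_2,v_3)=\frac12\sum_a(X_a^{(1)})^2U=-\frac12\sum_aX_a^{(1)}X_a^{(2)}U .
$$

These formulas show that

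$$
|F_a|\lesssim d_{12}\,(d_{13}\wedge d_{23}),\qquad|\Delta|\lesssim d_{13}d_{23}. \tag{3.1}
$$

From now on $F_a$ and $\Delta$ are evaluated at $(V_x,V_y,V_z)$ unless we say otherwise. By (2.1),

$$
dU_{xy}=\sum_a\int F_a\,(K_{xz}-K_{yz})\cdot\xi^a(dz,dt)+\mathcal HU_{xy}\,dt,\qquad\mathcal HU_{xy}:=\int M_{xyz}\Delta\,dz. \tag{3.2}
$$

**Lemma 3.1.** *One has $2\pi\Delta\le U_{xz}+U_{zy}-U_{xy}$. Consequently $\mathcal HU\le\mathcal LU$.*

*Proof.* Since $\frac12\sum_a(X_a^{(1)})^2S_{xy}=\frac1{2\pi}(S_{xz}S_{zy}-S_{xy})$, we have

$$
2\pi\Delta=2|S_{xy}|^2-2\operatorname{Re}(S_{xz}S_{zy}S_{yx})-2\pi\sum_a|X_a^{(1)}S_{xy}|^2 .
$$

The Gram determinant of the unit vectors $V_x,V_y,V_z$ is non-negative, that is,

$$
1-|S_{xy}|^2-|S_{xz}|^2-|S_{zy}|^2+2\operatorname{Re}(S_{xz}S_{zy}S_{yx})\ge0 .
$$

Adding it to the previous expression proves the claim. ∎

For the rest of the paper, fix $\frac12<\gamma<\beta<1$ and a homogeneous $\beta$-regular initial condition. Let $\delta>0$ be small, depending on $\gamma$. Put

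$$
\mu(dx\,dy)=r^{-4}dx\,dy,\qquad\zeta=\frac r{|x||y|},\qquad\chi_\pm=\chi(\gamma\pm\delta),
$$

and define, for $\ell\in\mathbb R$,

$$
w_t^\ell(x,y)=\min_\pm e^{-\chi_\pm t\pm2\delta\ell}\,\zeta^{2(\gamma\pm\delta)},\qquad Z_t^\ell=\int w_t^\ell\,U(t)\,d\mu .
$$

Then $w_0^\ell=\zeta^{2\gamma}e^{-2\delta|\log\zeta+\ell|}$. Moreover $w_t^\ell=e^{-\bar\chi t}w_0^{\ell'}$, where $\ell'-\ell$ depends only on $t$ and $\delta$, and

$$
\bar\chi=\tfrac12(\chi_++\chi_-)=\chi(\gamma)+O(\delta^2).
$$

The quantity we will iterate is

$$
\mathcal Y(t)=\int_{\mathbb R}\mathbb E\Big(\int w_0^\ell\,U(t)\,d\mu\Big)^\theta d\ell=e^{\theta\bar\chi t}\int_{\mathbb R}\mathbb E(Z_t^\ell)^\theta\,d\ell,\qquad\theta\in[\tfrac12,1). \tag{3.3}
$$

We often drop the index $\ell$. To estimate integrals, write

$$
\zeta^{2\gamma}d\mu=p\,r^{-2\gamma}dx\,dy,\qquad p=\frac{r^{4\gamma-4}}{|x|^{2\gamma}|y|^{2\gamma}},\qquad\mathsf a=\frac{4R_+^2}{R_-r}\ge2 .
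$$

One has $|\log\zeta+\log R_+|\le\log\mathsf a$, and so

$$
\mathsf a^{-2\delta}\le\frac{w_0^\ell}{\zeta^{2\gamma}e^{-2\delta|\log R_+-\ell|}}\le\mathsf a^{2\delta}. \tag{3.4}
$$

The function $p$ is homogeneous of degree $-4$. Since $\frac12<\gamma<1$, for all small $c>0$ and all $i\in\mathbb Z$,

$$
\int_{e^i\le R_+\le e^{i+1}}p\,\mathsf a^c\,dx\,dy=C_c<\infty. \tag{3.5}
$$

**Lemma 3.2.** *The expectations of $Z_t$ and of $\int w_t|\mathcal HU|\,d\mu$ are locally bounded in $t$. For almost every $t$,*

$$
\mathcal G_t:=-\int\big(\partial_tw_t\,U+w_t\,\mathcal HU\big)\,d\mu\ge0\quad\text{almost surely},
$$

*and $\mathbb E_0Z_t=Z_0-\mathbb E_0\int_0^t\mathcal G_s\,ds$ for all $t$. Moreover $\mathcal Y(0)<\infty$.*

*Proof.* We have $\mathbb EU_{xy}\lesssim r^{2\gamma}$, locally uniformly in time. Both $|\Delta|$ and $|U_{xz}+U_{zy}-U_{xy}|$ are $O(d_{xz}d_{yz})$, the latter because $d$ is a Hilbert space distance. By (2.2), their integrals against $M_{xyz}\,dz$ have mean $O(r^{2\gamma})$. By (3.4) and (3.5), $\int w_tr^{2\gamma}d\mu<\infty$. This gives the first claim, and the formula for $\mathbb E_0Z_t$ then follows from (3.2).

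In complex notation $\zeta=|1/x-1/y|$, and $M_{xyz}\,dz$ is invariant under inversion. Hence each of the two functions in the minimum defining $w$ solves $(\partial_t+\mathcal L)f=0$. It follows that $(\partial_t+\mathcal L)w\le0$ almost everywhere.

In inverted coordinates, $\log w$ is a Lipschitz function of $\log r$ with slopes in a compact subset of $(0,2)$. Therefore

$$
\int M_{xyz}|w_{xz}+w_{zy}-w_{xy}|\,dz\lesssim w_{xy}.
$$

The measure $M_{xyz}\,dz\,d\mu$ is symmetric in $(x,y,z)$. Restricting it to the symmetric sets $\{\Theta\le n\}$ and letting $n\to\infty$, we obtain $\int w\,\mathcal LU\,d\mu=\int U\mathcal Lw\,d\mu$. With Lemma 3.1 this gives $\mathcal G_t\ge0$.

Finally, since $\beta>\gamma$ and $U\le1$, for some small $c>0$ we have

$$
\mathbb EU_{xy}(0)\lesssim r^{2\gamma}e^{-c|\log r|}\le r^{2\gamma}\mathsf a^ce^{-c|\log R_+|}.
$$

By (3.4) and (3.5), $\mathbb EZ_0^\ell$ decays exponentially in $|\ell|$. Jensen's inequality gives $\mathcal Y(0)<\infty$. ∎

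## 4 Fractional moments of homogeneous fields

A *dipole field* is a measurable symmetric random field $u_{xy}\ge0$, translation invariant in law, such that $\sqrt u$ satisfies the triangle inequality almost surely for each triple of points. By Corollary 2.3, $U(t)$ is a dipole field. By Minkowski's inequality, so is

$$
\bar u=U(0)+\frac1\tau\int_0^\tau\mathbb E_0U(t)\,dt,\qquad\tau\in(0,1]. \tag{4.1}
$$

For a dipole field $u$, define

$$
m_i=e^{-(4+2\gamma)i}\int_{R_+\le e^i}u_{xy}\,dx\,dy,\qquad\mathcal N(u)=\sum_{i\in\mathbb Z}\mathbb E\,m_i^\theta .
$$

Given $\epsilon>0$ and a deterministic positive measure $\nu$ on pairs $(x,y)$, put

$$
\|\nu\|=\int\Theta(x,y)^\epsilon\,d\nu,\qquad\mathcal E_j(u,\nu)=\int\frac{u_{e^jx,\,e^jy}}{(e^jr)^{2\gamma}}\,d\nu .
$$

**Lemma 4.1.** *Let $\theta=1-1/\log(1/\delta)$, with $\delta$ small in terms of $\gamma$ and $\epsilon$. For every dipole field $u$,*

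$$
\mathbb Eu_{xy}^\theta\lesssim r^{2\gamma\theta}\mathcal N(u), \tag{4.2}
$$

$$
\sum_{j\in\mathbb Z}\mathbb E\,\mathcal E_j(u,\nu)^\theta\lesssim\|\nu\|^\theta\,\mathcal N(u), \tag{4.3}
$$

$$
\mathcal N(u)\lesssim\delta\int_{\mathbb R}\mathbb E\Big(\int w_0^\ell\,u\,d\mu\Big)^\theta d\ell. \tag{4.4}
$$

*Proof.* For $i\in\mathbb Z$ and $v\in\mathbb Z^2$, let $P_{i,v}$ be the set of pairs with $e^{i-3}\le r<e^{i-2}$ and $x\in e^{i-3}(v+[0,1)^2)$. Let $h$ be uniform in the disc of radius $e^{i-3}$ about $0$, and let $z$ be uniform in the disc of radius $e^i$ about $e^{i-3}v$.

For $(x,y)\in P_{i,v}$, average the inequality $u_{x+h,y+h}\le2u_{x+h,z}+2u_{z,y+h}$ over $h$ and $z$. This bounds the $h$-average of $r^{-2\gamma}u_{x+h,y+h}$ by a constant times a translate of $m_i$, and this translate does not depend on $(x,y)$. Translation invariance and Jensen's inequality for the average over $h$ give

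$$
\mathbb E\Big(\int_{P_{i,v}}r^{-2\gamma}u\,d\nu\Big)^\theta\lesssim\nu(P_{i,v})^\theta\,\mathbb E\,m_i^\theta .
$$

Taking a point mass proves (4.2).

Dilating $u$ by $e^j$ shifts the index of $m_i$ by $j$. By subadditivity of $s\mapsto s^\theta$, the left side of (4.3) is thus $\lesssim\mathcal N(u)\sum_{i,v}\nu(P_{i,v})^\theta$. On $P_{i,v}$ we have $e^{|i|}\lesssim\Theta$ and $\langle v\rangle\lesssim\Theta^2$. With $b_{i,v}=(e^{2|i|}\langle v\rangle)^{\epsilon/4}\lesssim\Theta^\epsilon$, Hölder's inequality gives

$$
\sum_{i,v}\nu(P_{i,v})^\theta\lesssim\|\nu\|^\theta\Big(\sum_{i,v}b_{i,v}^{-\theta/(1-\theta)}\Big)^{1-\theta}\lesssim\|\nu\|^\theta
$$

once $\epsilon\theta/(1-\theta)\ge12$. This proves (4.3).

The sum $\sum_ie^{-2\delta|i-\ell|}m_i$ is the integral of $u$ against a density $\lesssim R_+^{-4-2\gamma}e^{-2\delta|\log R_+-\ell|}$. By (3.4), the density of $w_0^\ell\,d\mu$ is at least this last expression times

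$$
(R_+/r)^{4-2\gamma}(R_+/R_-)^{2\gamma}\mathsf a^{-2\delta}\gtrsim1 .
$$

By Hölder's inequality for a sum with at most $3/\delta$ terms,

$$
\Big(\int w_0^\ell\,u\,d\mu\Big)^\theta\gtrsim\Big(\sum_{|i-\ell|\le1/\delta}m_i\Big)^\theta\gtrsim\delta^{1-\theta}\sum_{|i-\ell|\le1/\delta}m_i^\theta .
$$

Since $\delta^{1-\theta}=e^{-1}$, integrating in $\ell$ proves (4.4). ∎

For $t\le1$ we have $w_0\lesssim w_t$, so Lemma 3.2 gives $\int w_0^\ell\,\bar u\,d\mu\lesssim Z_0^\ell$. Therefore, uniformly in $\tau$,

$$
\mathcal N(\bar u)\lesssim\delta\,\mathcal Y(0). \tag{4.5}
$$

## 5 Short-time estimates

Let $\mathbb A=\{e^{-2}\le|z|\le e^2\}$. Fix a smooth $\phi\ge0$, supported in $\{e^{-1}\le|z|\le e\}$, with $\sum_j\phi(e^{-j}z)=1$ for $z\ne0$. The drift produced at scale $e^j$ is measured by

$$
\mathcal A_j=2\int_0^\tau(\tau-s)\,\mathbb E_0\iint w_s^\ell\,\phi(e^{-j}z)M_{xyz}\Delta(s)\,dz\,d\mu\,ds .
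$$

The next proposition expresses $\mathcal A_j$ as a covariance, up to a small error.

**Proposition 5.1.** *There exist $\epsilon>0$ and a measure $\nu_*$ with $\|\nu_*\|<\infty$ such that the following holds. For each $\sigma\in(0,1)$ there exist $\tau\in(0,1]$, $h_*\ge1$ and a measure $\nu_\sigma$ with $\|\nu_\sigma\|\le\sigma$, all depending only on $N,\gamma,\sigma$, with the following property.*

*For each $j\in\mathbb Z$ there is a stochastic integral $H^j$ against the noise in $e^j\mathbb A$, with $H^j_0=0$ and $|H^j|\le h_*$ on $[0,\tau]$, such that*

$$
\mathcal C_j:=\int\mathbb E_0\int_0^\tau w_t^\ell\,d\langle H^j,U_{xy}\rangle_t\,d\mu
$$

*satisfies, for all $\ell\in\mathbb R$ and $\delta\le\epsilon$,*

$$
|\mathcal A_j|\le\tau^2e^{-2\delta|j-\ell|}\mathcal E_j(\bar u,\nu_*),\qquad|\mathcal C_j-\mathcal A_j|\le\tau^2e^{-2\delta|j-\ell|}\mathcal E_j(\bar u,\nu_\sigma). \tag{5.1}
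$$

Since $w_t^\ell(e^jx,e^jy)=e^{-2\gamma j}w_t^{\ell-j}(x,y)$ and $\mu$ is scale invariant, Corollary 2.3(a) reduces the proposition to $j=0$. In this case we bound the weight, for $t\le1$, by

$$
w_t^\ell\,d\mu\le e^{-2\delta|\ell|}\,\Theta^{6\epsilon}\,p\,r^{-2\gamma}dx\,dy. \tag{5.2}
$$

### 5.1 Power counting

For a tuple $\mathbf x$, let

$$
\mathcal R(\mathbf x)=\sum_{i<l}|x_i-x_l|^{-2\gamma}U_{x_ix_l},\qquad\text{so that}\qquad d_{x_ix_l}\le|x_i-x_l|^\gamma\,\mathcal R^{1/2}.
$$

Every error below is a product of two distances $d$ times a deterministic kernel. It is therefore bounded by $q(\mathbf x)\mathcal R(\mathbf x)$, where $q$ is computed as if $V$ were $\gamma$-Hölder. If $\nu$ is the sum of the two-point marginals of $q(\mathbf x)\,d\mathbf x$, then

$$
\mathbb E_0\int_0^\tau\!\!\int q\,\mathcal R\,d\mathbf x\,ds\le\tau\,\mathcal E_0(\bar u,\nu),\qquad\|\nu\|\lesssim\int q\,\Theta^\epsilon\,d\mathbf x. \tag{5.3}
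$$

All our kernels will be compared with

$$
q_*(x,y,z)=\mathbf 1_{\mathbb A}(z)\,p\,r^{1-\gamma}\big(r_-^{\gamma-2}+\varrho^\gamma r_-^{-1}\big)\,r_+^{-1}.
$$

**Lemma 5.2.** *There exists $\epsilon_0>0$ such that $\int q_*\Theta^{\epsilon_0}\,dx\,dy\,dz<\infty$.*

*Proof.* For $z\in\mathbb A$ we have $\Theta\lesssim\mathsf a\,e^{|\log R_+|}(1+r_-^{-1})$. Let $I=p^{-1}\int q_*(1+r_-^{-1})^{\epsilon_0}dz$. There are three regions.

- If $R_+\le e^{-3}$, then $r_\pm\asymp1$, so $I\lesssim R_+^{1-\gamma}$.
- If $e^{-3}\le R_+\le e^3$, use $r_+^{-1}\lesssim r^{\gamma-1-2\epsilon_0}r_-^{2\epsilon_0-\gamma}$ to get $I\lesssim r^{-2\epsilon_0}$.
- If $R_+\ge e^3$, then $r_+\asymp\varrho\gtrsim r$, so $I\lesssim(1+R_-)^{-1}$.

For small $\epsilon_0$, in all three cases $I\lesssim\mathsf a^{2\epsilon_0}e^{-2\epsilon_0|\log R_+|}$. The claim follows from (3.5). ∎

### 5.2 Derivatives of the noise coefficient

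We now apply $\mathcal D^b_{z'}$ to $F_a(V_x,V_y,V_z)$. It acts on all three variables, with parameter $v_4=V_{z'}$. Let $D=\sum_{i<l\le4}d_{il}$. For smooth functions on $\bar G^4$, integration along geodesics gives two bounds.

- **(V1)** A function which vanishes to second order on the diagonal, and vanishes on $\{v_i=v_l\}$, is $O(d_{il}D)$.
- **(V2)** A function which vanishes on $\{v_1=v_2\}$ and on $\{v_3=v_4\}$ is $O(d_{12}d_{34})$.

By (3.1), $F_a$ vanishes on $\{v_1=v_2\}$ and to second order on the diagonal. The field $X_b^{(i)}$ vanishes on $\{v_i=v_4\}$, and hence preserves second-order vanishing on the diagonal. The fields $X_b^{(12)}:=X_b^{(1)}+X_b^{(2)}$ and $X_b^{(3)}$ are tangent to $\{v_1=v_2\}$. For fixed $b$, all these fields commute.

**Lemma 5.3.** *There is a kernel $q_1(x,y,z,z')$ such that, for $z\in\mathbb A$ and all small $\epsilon>0$,*

$$
|\mathcal D^b_{z'}\cdot\mathcal D_{z'}^bF_a|+\mathbf 1_{\mathbb A}(z')|\mathcal D^b_{z'}F_a|\le q_1\mathcal R,\qquad\int q_1\Theta^\epsilon\,dz'\lesssim r^\gamma\varrho^\gamma\,\Theta(x,y,z)^{C\epsilon}.
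$$

*Proof.* Write $(x_1,x_2,x_3)=(x,y,z)$, $r_i=|x_i-z'|$, $J_i=|\mathcal K(x_i,z')|$ and $\varrho'=\varrho+|z'|$. Then $D\lesssim\varrho'^\gamma\mathcal R^{1/2}$. We use the decomposition

$$
\mathcal D_{z'}^b=\mathcal K(y,z')X_b^{(12)}+\mathcal K(z,z')X_b^{(3)}+(K_{xz'}-K_{yz'})X_b^{(1)}. \tag{5.4}
$$

By (V1), the first two fields produce a factor $d_{12}D$ and the third a factor $d_{14}D$. Also $|K_{xz'}-K_{yz'}|\,r_1^\gamma\lesssim r^\gamma(r_1^{-1}+r_2^{-1})$. Hence, for $z'\in\mathbb A$,

$$
|\mathcal D^b_{z'}F_a|\lesssim\mathcal R\,r^\gamma\varrho^\gamma\sum_i(1+r_i^{-1}).
$$

For the second derivative, suppose first that $r_1\le2r$. By (V1), $|X_b^{(i)}X_b^{(l)}F_a|\lesssim(d_{i4}\wedge d_{l4})D$. This gives the kernel

$$
\varrho'^\gamma\sum_iJ_i^2r_i^\gamma .
$$

If $r_1>2r$, we square (5.4) and use (V2) for $(X_b^{(3)})^2F_a$. This gives the kernel

$$
r^\gamma\Big(\varrho'^\gamma(J_2+r_1^{-1})(J_1+J_2+J_3)+J_3^2r_3^\gamma\Big).
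$$

It remains to integrate in $z'$. We have $J_i\le r_i^{-1}+\langle z'\rangle^{-1}$. By (2.3), $J_3\lesssim r_3^{-1}$, and $J_i\lesssim\varrho|z'|^{-2}$ for $|z'|\ge20\varrho$. So the region $|z'|\le20\varrho$ contributes $O\big(r^\gamma\varrho^\gamma\log(2+\varrho+1/r)\big)$. On its complement the kernel is $O(r^\gamma\varrho|z'|^{\gamma-3})$, which contributes $O(r^\gamma\varrho^\gamma)$.

Let $\Theta_0=\Theta(x,y,z)$. At distance $\rho\le\Theta_0^{-1}/4$ from one of the points $0,x,y,z$, the kernels are $O(r^\gamma\varrho^\gamma\Theta_0^\gamma\rho^{\gamma-2})$. The integral thus converges with a power to spare at these points and at infinity. Inserting $\Theta^\epsilon$ therefore costs at most a factor $\Theta_0^{C\epsilon}$. ∎

We also need a form of continuity in time.

**Lemma 5.4.** *Let $s\le\tau$, and let $\Lambda$ be a random variable with $|\Lambda|\lesssim1$ and $\mathbb E_0|\Lambda|\lesssim\sqrt\tau$. Then*

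$$
\mathbb E_0\big[|\Lambda|\,U_{xy}(s)\big]\lesssim\sqrt\tau\Big(\bar u_{xy}+\int M_{xyz}(\bar u_{xz}\bar u_{zy})^{1/2}dz\Big).
$$

*Proof.* Let $I_t=\int M_{xyz}d_{xz}d_{yz}\,dz$. By (3.1) and (3.2), the drift of $U_{xy}$ is $O(I_t)$ and its quadratic variation grows at rate $O(U_{xy}I_t)$. Put

$$
\mathcal I=\mathbb E_0\int_0^\tau I_t\,dt,\qquad\mathcal U=\mathbb E_0\sup_{t\le\tau}|U_{xy}(t)-U_{xy}(0)| .
$$

The Burkholder–Davis–Gundy inequality gives $\mathcal U\lesssim\mathcal I+\big((U_{xy}(0)+\mathcal U)\,\mathcal I\big)^{1/2}$. Hence $\mathcal U\lesssim\sqrt\tau\,(U_{xy}(0)+\mathcal I/\tau)$.

By Cauchy–Schwarz, $\mathcal I/\tau\le\int M_{xyz}(\bar u_{xz}\bar u_{zy})^{1/2}dz$. Finally, $\mathbb E_0[|\Lambda|U_{xy}(s)]\lesssim\sqrt\tau\,U_{xy}(0)+\mathcal U$. ∎

### 5.3 The second-order expansion

*Proof of Proposition 5.1.* We take $j=0$, and $\epsilon$ a sufficiently small multiple of $\epsilon_0$. Since $r\le2r_+$, (3.1) gives

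$$
\mathbf 1_{\mathbb A}(z)\,p\,r^{-2\gamma}M_{xyz}|\Delta|\lesssim q_*\mathcal R. \tag{5.5}
$$

With (5.2), (5.3) and Lemma 5.2, this proves the first bound in (5.1).

**Step 1: the martingale.** Let $\varphi$ be a smooth radial probability density supported in $\{\frac12\le|z|\le1\}$, and let $\varphi_\eta=\eta^{-2}\varphi(\cdot/\eta)$ for $\eta\le\frac1{10}$. Let $\mathbf n$ be a unit vector orthogonal to $z-z'$, and define

$$
C_\eta(z,z')=\big(\phi(z)+\phi(z')\big)\,\varphi_\eta(z-z')\;\mathbf n\otimes\mathbf n .
$$

This is a smooth symmetric kernel, supported in the interior of $\mathbb A^2$, and $\int C_\eta(z,z')\,dz'\to\phi(z)\,\mathrm{Id}$ as $\eta\to0$. By a Fourier expansion and polarisation,

$$
C_\eta(z,z')=\sum_lc_l\,f_l(z)\otimes f_l(z'),\qquad\sum_l|c_l|<\infty,
$$

where the $f_l\colon\mathbb R^2\to\mathbb R^2$ satisfy $|f_l|\le\mathbf 1_{\mathbb A}$. Put

$$
W_t^{l,a}=\int_0^t\!\!\int f_l\cdot\xi^a,\qquad\Lambda_t^{l,a}=\exp\Big(iW_t^{l,a}+\frac t2\|f_l\|_{L^2}^2\Big),\qquad H^0=\sum_{l,a}c_l\big(1-\operatorname{Re}\Lambda^{l,a}\big).
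$$

On $[0,1]$, $H^0$ is bounded by a constant $h_*$ depending on $\eta$. Furthermore $|\Lambda_s^{l,a}|\lesssim1$, $\mathbb E_0|\Lambda_s^{l,a}-1|\lesssim\sqrt s$, and

$$
dH^0=\sum_{l,a}c_l\operatorname{Im}\Lambda^{l,a}\,dW^{l,a},\qquad d\operatorname{Im}\Lambda^{l,a}=\operatorname{Re}\Lambda^{l,a}\,dW^{l,a}.
$$

By (3.2),

$$
\mathcal C_0=\sum_{l,a}c_l\int_0^\tau\!\!\iint w_t\,f_l(z)\cdot(K_{xz}-K_{yz})\;\mathbb E_0\big[\operatorname{Im}\Lambda^{l,a}_t\,F_a(t)\big]\,dz\,d\mu\,dt .
$$

This converges absolutely, because $|F_a|\lesssim r^\gamma\varrho^\gamma\mathcal R$ for $z\in\mathbb A$, and

$$
\mathbf 1_{\mathbb A}(z)\,p\,r^{-2\gamma}|K_{xz}-K_{yz}|\,r^\gamma\varrho^\gamma\le q_*. \tag{5.6}
$$

**Step 2: expansion in time.** Fix $x,y,z,l,a$. By (2.1) and the product rule,

$$
\mathbb E_0\big[\operatorname{Im}\Lambda_t\,F_a(t)\big]=\mathbb E_0\int_0^t\!\!\int\Big(\operatorname{Re}\Lambda_s\;f_l(z')\cdot\mathcal D^a_{z'}F_a+\frac12\operatorname{Im}\Lambda_s\sum_b\mathcal D^b_{z'}\cdot\mathcal D^b_{z'}F_a\Big)\,dz'\,ds .
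$$

We replace $\Lambda_s$ by $1$ on the right. By Lemma 5.3, this changes the integrand by $O(|\Lambda_s-1|\,q_1\mathcal R)$.

Apply Lemma 5.4 to each term of $\mathcal R$. The integral in that lemma adds one point to the tuple. As in (2.2),

$$
\int M_{xyz}|x-z|^\gamma|y-z|^\gamma\,\Theta(x,y,z)^\epsilon\,dz\lesssim r^{2\gamma}\Theta(x,y)^{C\epsilon},
$$

so the extra point only changes the power of $\Theta$. By (5.2), (5.6) and Lemmas 5.2 and 5.3, the total error in $\mathcal C_0$ is at most $\tau^2e^{-2\delta|\ell|}\mathcal E_0(\bar u,\nu)$, for a measure with $\|\nu\|\lesssim\sqrt\tau\sum_l|c_l|$.

After summing over $l$ and $a$, the remaining term is

$$
\int_0^\tau\!\!\int_0^t\mathbb E_0\iint w_t\,\mathcal J_\eta(s)\,dz\,d\mu\,ds\,dt,\qquad\mathcal J_\eta=\int(K_{xz}-K_{yz})\cdot C_\eta(z,z')\sum_a\mathcal D^a_{z'}F_a\,dz'. \tag{5.7}
$$

**Step 3: the limit $\eta\to0$.** We show that $\mathcal J_\eta$ is close to $2\phi(z)M_{xyz}\Delta$.

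The function $\sum_aF_aT_a$ is invariant under simultaneous left multiplication of its arguments, and equivariant under simultaneous right multiplication. Since $[T_a,T_a]=0$, it follows that $(X_a^{(12)}+X_a^{(3)})F_a=0$. Thus $k(z')$ drops out of $\mathcal D_{z'}^aF_a$. The singular kernel $K(z-z')$ drops out of (5.7) too, because it is orthogonal to $\mathbf n$. Therefore

$$
\mathbf n\cdot\sum_a\mathcal D^a_{z'}F_a=\mathbf n\cdot\big(K_{xz'}\Phi_1+K_{yz'}\Phi_2\big),\qquad\Phi_i=\sum_aX_a^{(i)}F_a .
$$

On $\{v_4=v_3\}$ we have $\Phi_1=2\Delta$ and $\Phi_2=-2\Delta$. Put $\Psi_1=\Phi_1-2\Delta$ and $\Psi_2=\Phi_2+2\Delta$. By (V1) and (V2),

$$
|\Psi_i|\lesssim d_{34}D,\qquad|\Psi_1+\Psi_2|\lesssim d_{12}d_{34}.
$$

We need the averaging bound

$$
\int\varphi_\eta(z-z')\,|K_{xz'}-K_{yz'}|\,dz'\lesssim\frac{r\log(2+1/r)}{(r_-+\eta)(r_++\eta)}. \tag{5.8}
$$

It follows from $|K_{xz'}-K_{yz'}|=r/(|x-z'||y-z'|)$ by separating the cases $r_+\ge4\eta$ and $r_+<4\eta$.

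The contribution of $\pm2\Delta$ to $\mathcal J_\eta$ is $2\Delta M^\eta_{xyz}$, where

$$
M^\eta_{xyz}=\int(K_{xz}-K_{yz})\cdot C_\eta(z,z')\,(K_{xz'}-K_{yz'})\,dz' .
$$

For $z\ne x,y$ we have $M^\eta\to\phi(z)M$. By (5.8), $|M^\eta|\lesssim\mathbf 1_{\mathbb A}(z)\,M\log(2+1/r)$. By (5.5), Lemma 5.2 and dominated convergence, replacing $M^\eta$ by $\phi M$ produces an error of the form (5.3) with $\|\nu\|\to0$ as $\eta\to0$.

For the contribution of the $\Psi_i$, suppose that $|y-z|=r_+$, the other case being symmetric. Write

$$
K_{xz'}\Psi_1+K_{yz'}\Psi_2=(K_{xz'}-K_{yz'})\Psi_1+K_{yz'}(\Psi_1+\Psi_2).
$$

Here $d_{34}\le\eta^\gamma\mathcal R^{1/2}$ and $D\lesssim(r_++\eta)^\gamma\mathcal R^{1/2}$. The $\varphi_\eta$-average of $|K_{yz'}|$ is $O(1/(r_++\eta))$. Using (5.8) and $r\le2r_+$, we find that the corresponding kernel, multiplied by $p\,r^{-2\gamma}$ and integrated in $z'$, is at most a constant times

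$$
\mathbf 1_{\mathbb A}(z)\,\frac{p\,r^{1-\gamma}}{r_-r_+}\,\frac{\eta^\gamma}{r_-+\eta}\,\log(2+1/r)\lesssim\eta^c\,\Theta(x,y,z)^{2c}\,q_*,\qquad c=\epsilon_0/4 .
$$

Inserting $\Theta(x,y,z,z')^\epsilon$ into these averages costs a factor $(\Theta(x,y,z)/\eta)^{C\epsilon}$. For small $\epsilon$, this error therefore also has $\|\nu\|\to0$ as $\eta\to0$.

**Step 4: choice of constants.** We have replaced $\mathcal J_\eta$ in (5.7) by $2\phi M\Delta$. Replacing also $w_t$ by $w_s$ turns (5.7) into $\mathcal A_0$. Since $|w_t-w_s|\lesssim\tau w_0$, (5.5) shows that this last error has $\|\nu\|\lesssim\tau$.

Choose $\eta$ so that the errors of Step 3 have total size at most $\sigma/2$. Then choose $\tau$ so that the same holds for the remaining errors. ∎

## 6 Finishing the proof

*Proof of Proposition 1.5.* We will choose constants in the following order: $\sigma$ small and $L\ge1$ large, which fixes $\tau$ and $h_*$ in Proposition 5.1; then $\omega_0$ small; then $\delta$ small. Throughout,

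$$
\theta=1-\frac1{\log(1/\delta)},\qquad\omega=\omega_0\,\delta\,(1-\theta).
$$

Fix $\ell$. Let $J=\{j\in\mathbb Z:|j-\ell|\le L/\delta\}$ and $H=\sum_{j\in J}H^j$. The martingales $H^j$ and $H^{j'}$ are orthogonal if $|j-j'|\ge4$. Hence

$$
|H|\le3Lh_*/\delta,\qquad\mathbb E_0H_\tau^2\le21Lh_*^2/\delta. \tag{6.1}
$$

For small $\omega_0$ we thus have $|\omega H|\le(1-\theta)/2$ and $\omega\le1/6$. We collect the errors in

$$
E=\sum_{j\in J}e^{-2\delta|j-\ell|}\mathcal E_j(\bar u,\nu_\sigma)+\sum_{j\notin J}e^{-2\delta|j-\ell|}\mathcal E_j(\bar u,\nu_*),
$$

which is a function of $V(0)$.

**Step 1: the tilt lowers the mean.** Let $\Gamma=\mathbb E_0\int_0^\tau\mathcal G_t\,dt\ge0$. Since $\chi_\pm>1$, we have $-\partial_tw\ge w$, and so $\int w_s\,\mathcal HU\,d\mu\ge Z_s-\mathcal G_s$. Also $\mathbb E_0Z_s\ge Z_0-\Gamma$ by Lemma 3.2. It follows that

$$
\sum_{j\in\mathbb Z}\mathcal A_j\ge2\int_0^\tau(\tau-s)\,\mathbb E_0(Z_s-\mathcal G_s)\,ds\ge\tau^2Z_0-3\Gamma .
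$$

By Proposition 5.1, $\sum_{j\in J}\mathcal C_j\ge\tau^2(Z_0-E)-3\Gamma$.

Now apply Itô's formula to $(1-\omega H_t)\,w_tU_{xy}(t)$, take $\mathbb E_0$, and integrate against $\mu$. Since $1-\omega H\ge\frac12$ and $\mathcal G\ge0$,

$$
\begin{aligned}
\mathbb E_0\big[(1-\omega H_\tau)Z_\tau\big]&=Z_0-\mathbb E_0\int_0^\tau(1-\omega H_t)\,\mathcal G_t\,dt-\omega\sum_{j\in J}\mathcal C_j\\
&\le Z_0-\big(\tfrac12-3\omega\big)\Gamma-\omega\tau^2(Z_0-E)\\
&\le Z_0-\omega\tau^2(Z_0-E).
\end{aligned} \tag{6.2}
$$

**Step 2: the cost of the tilt.** By Hölder's inequality,

$$
\mathbb E_0Z_\tau^\theta\le\big(\mathbb E_0[(1-\omega H_\tau)Z_\tau]\big)^\theta\,\big(\mathbb E_0(1-\omega H_\tau)^{-\theta/(1-\theta)}\big)^{1-\theta}.
$$

For $m\ge1$ and $|y|\le1/(2m)$ one has $(1-y)^{-m}\le1+my+Cm^2y^2$. Using $\mathbb E_0H_\tau=0$ and (6.1), the second factor is at most

$$
\exp\Big(\frac{C\omega^2Lh_*^2}{\delta(1-\theta)}\Big)=\exp\big(CLh_*^2\,\omega_0\,\omega\big).
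$$

Choose $\omega_0$ so that $CLh_*^2\omega_0\le\tau^2/8$. Since $\theta\ge\frac12$, (6.2) gives

$$
\mathbb E_0Z_\tau^\theta\le e^{-\omega\tau^2/8}Z_0^\theta\qquad\text{on }\{E\le Z_0/2\}. \tag{6.3}
$$

On the complementary event we only use $\mathbb E_0Z_\tau^\theta\le Z_0^\theta$, which follows from Lemma 3.2 and Jensen's inequality.

**Step 3: the errors are usually small.** By subadditivity, (4.3) and (4.5),

$$
\int\mathbb E\big[Z_0^\theta\,\mathbf 1_{E>Z_0/2}\big]\,d\ell\le2\int\mathbb E\,E^\theta\,d\ell\lesssim\frac{\sigma^{1/2}+e^{-L}}\delta\,\mathcal N(\bar u)\lesssim\big(\sigma^{1/2}+e^{-L}\big)\,\mathcal Y(0).
$$

The implicit constant does not depend on $\sigma,L,\tau$ or $\delta$. We fix $\sigma$ and $L$ so that the left side is at most $\mathcal Y(0)/2$. Integrating (6.3) in $\ell$ and recalling (3.3), we obtain

$$
e^{-\theta\bar\chi\tau}\,\mathcal Y(\tau)\le\tfrac12\big(1+e^{-\omega\tau^2/8}\big)\,\mathcal Y(0)\le e^{-\omega\tau^2/32}\,\mathcal Y(0). \tag{6.4}
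$$

**Step 4: iteration.** By Corollary 2.3(b), after independent Haar rotations, which do not affect $U$, the field $V(t)$ is again a homogeneous $\beta$-regular initial condition. None of the constants in (6.4) depends on the initial condition, so we may iterate. Between multiples of $\tau$ we use $\mathcal Y(t+s)\le e^{\theta\bar\chi s}\mathcal Y(t)$, which follows from Lemma 3.2. This gives

$$
\mathcal Y(t)\lesssim e^{\theta(\chi(\gamma)-\kappa)t}\,\mathcal Y(0),\qquad\kappa=\frac{\omega_0\tau}{32}\,\frac\delta{\log(1/\delta)}-C\delta^2 .
$$

Here $\omega_0$, $\tau$ and $C$ do not depend on $\delta$. We fix $\delta$ so small that $\kappa>0$ and $2\gamma\theta>1$.

Finally, (4.2) and (4.4) give $\mathbb EU_{xy}(t)^\theta\lesssim r^{2\gamma\theta}\mathcal Y(t)$, and $\mathcal Y(0)<\infty$ by Lemma 3.2. This proves (1.4). ∎

## 7 Symbolic index

| Symbol | Meaning | Location |
|---|---|---|
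| $S_{xy}$, $U_{xy}$ | Dipole, and adjoint amplitude | Sections 1, 1.2 |
| $K$, $\mathcal K$, $M$ | Emission kernels and dipole kernel | Section 1.1, (1.2) |
| $\mathcal L$, $\chi$, $\lambda_*$ | BFKL operator, eigenvalue and exponent | Section 1.1, (1.3) |
| $X_a$, $\mathcal D_z^a$ | Vector fields along which the noise acts | Section 1.1, (2.1) |
| $F_a$, $\Delta$, $\mathcal HU$ | Noise coefficient, drift density and drift of $U$ | (3.2) |
| $w^\ell$, $Z^\ell$, $\mathcal G$ | Weight, supermartingale and its loss rate | Section 3 |
| $\mathcal Y$ | Fractional moment, integrated over scales | (3.3) |
| $\bar u$, $\mathcal N$, $\mathcal E_j$ | Averaged amplitude, its size, error functionals | Section 4 |
| $\Theta$, $\mathcal R$, $q_*$ | Power counting quantities | Sections 1.4, 5.1 |
| $H^j$, $\mathcal A_j$, $\mathcal C_j$ | Test martingale, drift and covariance at scale $e^j$ | Proposition 5.1 |

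## References

[Bal96] I. Balitsky. Operator expansion for high-energy scattering. *Nucl. Phys. B* 463 (1996), 99.

[Beu10] G. Beuf. Universal behavior of the gluon saturation scale at high energy including full NLL BFKL effects. arXiv:1008.0498.

[BIW03] J.-P. Blaizot, E. Iancu, H. Weigert. Non linear gluon evolution in path-integral form. *Nucl. Phys. A* 713 (2003), 441.

[CV06] F. Comets, V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. *ALEA* 2 (2006), 267.

[DGLT09] B. Derrida, G. Giacomin, H. Lacoin, F. L. Toninelli. Fractional moment bounds and disorder relevance for pinning models. *Comm. Math. Phys.* 287 (2009), 867.

[EZG94] K. D. Elworthy, H. Z. Zhao, J. G. Gaines. The propagation of travelling waves for stochastic generalized KPP equations. *Math. Comput. Modelling* 20 (1994), 131.

[GLT10] G. Giacomin, H. Lacoin, F. L. Toninelli. Marginal relevance of disorder for pinning models. *Comm. Pure Appl. Math.* 63 (2010), 233.

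[IIM02] E. Iancu, K. Itakura, L. McLerran. Geometric scaling above the saturation scale. *Nucl. Phys. A* 708 (2002), 327.

[ILM01] E. Iancu, A. Leonidov, L. McLerran. Nonlinear gluon evolution in the color glass condensate I. *Nucl. Phys. A* 692 (2001), 583.

[IT05] E. Iancu, D. N. Triantafyllopoulos. A Langevin equation for high energy evolution with pomeron loops. arXiv:hep-ph/0411405.

[JKLW97] J. Jalilian-Marian, A. Kovner, A. Leonidov, H. Weigert. The BFKL equation from the Wilson renormalization group. *Nucl. Phys. B* 504 (1997), 415.

[KKRW09] Y. V. Kovchegov, J. Kuokkanen, K. Rummukainen, H. Weigert. Subleading-$N_c$ corrections in non-linear small-$x$ evolution. arXiv:0812.3238.

[Kov99] Y. V. Kovchegov. Small-$x$ $F_2$ structure function of a nucleus including multiple pomeron exchanges. *Phys. Rev. D* 60 (1999), 034008.

[Lac10] H. Lacoin. New bounds for the free energy of directed polymers in dimension 1+1 and 1+2. *Comm. Math. Phys.* 294 (2010), 471.

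[LM13] T. Lappi, H. Mäntysaari. On the running coupling in the JIMWLK equation. arXiv:1212.4825.

[LT26] T. Lappi, D. N. Triantafyllopoulos. When JIMWLK evolution really matters: the example of incoherent diffraction. arXiv:2604.26123.

[MP03] S. Munier, R. Peschanski. Geometric scaling as traveling waves. *Phys. Rev. Lett.* 91 (2003), 232001.

[MT02] A. H. Mueller, D. N. Triantafyllopoulos. The energy dependence of the saturation momentum. arXiv:hep-ph/0205167.

[Mue94] A. H. Mueller. Soft gluons in the infinite-momentum wave function and the BFKL pomeron. *Nucl. Phys. B* 415 (1994), 373.

[Mun14] S. Munier. Lecture notes on "Quantum chromodynamics and statistical physics". arXiv:1410.6478.

[MV94] L. McLerran, R. Venugopalan. Computing quark and gluon distribution functions for very large nuclei. *Phys. Rev. D* 49 (1994), 2233.

[RW04] K. Rummukainen, H. Weigert. Universal features of JIMWLK and BK evolution at small $x$. arXiv:hep-ph/0309306.

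[Wei02] H. Weigert. Unitarity at small Bjorken $x$. *Nucl. Phys. A* 703 (2002), 823.
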